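\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem*{theoA}{Theorem A}
\newtheorem*{theoB}{Theorem B}
\newtheorem*{theoC}{Theorem C}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\VV}{\mathbb V}
\newcommand{\HH}{\mathfrak H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\zz}{\mathfrak z}
\newcommand{\ph}{\varphi}
\newcommand{\s}{\sigma}
\newcommand{\back}{\backslash}
\newcommand{\SC}{\mathrm{SC}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
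\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\GSpin}{\mathrm{GSpin}}
\newcommand{\Sym}{\mathrm{Sym}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}

\title[The subring of special cycles]{The subring of special cycles: duality,
connected components and the non-compact case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

This paper is about the relations among the cohomology classes of special cycles on orthogonal
Shimura varieties. Let $F$ be a totally real field of degree $d$, and let $V$ be a quadratic space
over $F$ of dimension $m+2\ge 3$ with
\begin{equation}\label{sig}
\mathrm{sig}(V)=(m,2)^{d_+}\times(m+2,0)^{d-d_+}.
\end{equation}
The special cycles, of codimensions $nd_+$ with $0\le n\le m$, span a subring of the cohomology of the
Shimura variety of $V$. For compact varieties, Kudla \cite[Theorem B]{K20} proved that the quotient of
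this ring by the radical of its intersection pairing depends only on $V(\A_f)$. His theorem compares
intersection numbers, summed over all connected components. We remove the quotient, the sum over
components, and the compactness assumption.

First, we prove that in the compact case the radical is zero. Thus homological and numerical
equivalence agree for special cycles of every codimension, and Kudla's isomorphisms hold between the
subrings of cohomology themselves. These subrings satisfy the hard Lefschetz theorem and the
Hodge--Riemann relations.

Second, the ring restricts injectively and isometrically to every connected component. Hence the
comparison holds between any component of one variety and any component of the other. Such a refinement is
asked for in the introduction and in Remark 3.8(ii) of \cite{K20}.

Finally, we extend the comparison to isotropic $V$, where the varieties are not compact and intersection
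cohomology takes the place of cohomology. Remark 3.8(i) of \cite{K20} anticipates correction terms here. We show
that there are none when $F\ne\Q$, which is the only case in which there are two different
spaces to compare. The main input is a Siegel--Weil formula, Theorem A in Section~\ref{sec2}, which holds on each
component and needs no regularization outside Weil's range of convergence.

Apart from \cite{K20}, the closest earlier work is that of Bruinier and Zuffetti \cite{BZ}. For $F=\Q$ and genus
$n<(m+2)/4$, they show that Kudla--Millson lifts of cusp forms have primitive classes, and they match the
Lefschetz decomposition of the generating series with its decomposition into Klingen Eisenstein series. We
borrow from them the idea of separating the cuspidal part by induction on the genus. Their proof uses the
convergence of Klingen series and the surjectivity theorem of \cite{BLMM}, which, like that of \cite{BMM},
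is confined to small codimension. In place of these we use a pointwise computation in the Fock model, in the
spirit of Howe's theory of harmonics \cite{Howe}, and it works in every genus. The harmonicity of such lifts
goes back to Kudla and Millson \cite{KM88}.

\subsection{Background}\label{sec1.1}
We follow \cite{K97,K19,K20}. Fix the space $\VV$ of finite ad\`elic points of some quadratic space as in
\eqref{sig}. A \emph{realization} of $\VV$ is a space $V$ as in \eqref{sig}, with $0\le d_+\le d$, together
with an isometry $V(\A_f)\simeq\VV$. Let $\Sigma_+$ be its set of indefinite places. The parity of
$d_+=|\Sigma_+|$ is determined by $\VV$, and every set of real places of this parity occurs.
\emph{We assume throughout that $\VV$ has an anisotropic realization.} This is automatic for $F\neq\Q$. For $F=\Q$
all realizations are isometric, so no pair of distinct spaces is excluded.

Put $G=R_{F/\Q}\GSpin(V)$, with spinor norm $\nu$. Let $D_\s$ be the space of oriented negative planes in
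$V_\s$, and let $D=\prod_{\s\in\Sigma_+}D_\s$. For a neat compact open subgroup $K$, always taken small enough for
the data at hand, put
$$S_K=G(\Q)\back D\times G(\A_f)/K,\qquad H^\bullet(S)=\varinjlim_K H^\bullet(S_K,\C).$$
Suppose that $d_+\ge1$. A \emph{component} $X$ of $S$ is the system of connected components
$X_K=\Gamma\back D^+$ of the $S_K$ determined by a component $D^+$ of $D$ and an element $g_0\in G(\A_f)$.
We put $H^\bullet(X)=\varinjlim H^\bullet(X_K,\C)$. The letter $Y$ will denote either $S$ or a component.

Let $\Omega_\s$ be the Chern form of the dual of the tautological line bundle on $D_\s$, so that $-\Omega_\s$ is an
invariant K\"ahler form. Put $\Omega=\bigwedge_{\s\in\Sigma_+}\Omega_\s$ and $c=[\Omega]$. For an integrable form $\beta$ of
top degree, set
$$\deg_Y\beta=\int_{Y_K}\beta\Big/\int_{Y_K}\Omega^m .$$
The degree used in \cite{K20} is $2(-1)^{md_+}\deg_S$, and this factor is the same for all realizations.

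For $x\in V^n$, let $Q(x)=\frac12((x_i,x_j))$, let $U(x)$ be the span of the $x_i$, and let $D_x\subset D$ be the locus of
planes orthogonal to $U(x)$. For $T\in\Sym_n(F)$ and $\ph\in S(\VV^n)$, the special cycle $Z(T,\ph)$ is given on $X_K$ by
the current
\begin{equation}\label{defZ}
\sum_{x\in\Gamma\back V^n,\ Q(x)=T}\ph(g_0^{-1}x)\ \delta_{\Gamma_x\back D_x^+}\wedge\Omega^{\,n-\dim U(x)},
\end{equation}
where only those $x$ with $U(x)$ totally positive definite are included. The classes $[Z(T,\ph)]$ span a space
$\SC^n(V)^\natural\subset H^{2nd_+}(S)$, with $\SC^0(V)^\natural=\C$, and
\begin{equation}\label{prod}
[Z(T_1,\ph_1)]\cdot[Z(T_2,\ph_2)]=\sum_{T=\left(\begin{smallmatrix}T_1&*\\ {*}&T_2\end{smallmatrix}\right)}[Z(T,\ph_1\otimes\ph_2)].
\end{equation}
If $d_+=0$, we take $Y=S$. Then $S_K$ is finite, forms are functions, $\Omega=1$, $\deg_S$ is the mean value, and $Z(T,\ph)$ is the
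representation number $g\mapsto\sum_{Q(x)=T}\ph(g^{-1}x)$. In this case the grading by $n$ is kept as a
label, and products of degree greater than $m$ are set equal to zero \cite[\S4]{K20}.

For anisotropic $V$, the reduced ring $\SC^\bullet(V)$ is the quotient of $\SC^\bullet(V)^\natural$ by the radical of
the pairing $\deg_S(z_1z_2)$. Let $z(T,\ph)$ be the image of $[Z(T,\ph)]$. Kudla's comparison
\cite[Theorems B and 4.8]{K20} says that this ring, with its generators $z(T,\ph)$ and its degree map $\deg$, does not depend on
the anisotropic realization. We denote it by $\cR^\bullet$. The comparison is stated there for $d_+<d$, and we
recover it for all anisotropic $V$ in Section~\ref{sec4}.

\subsection{Results}
The Kudla--Millson lifts mentioned below are those of Hilbert--Siegel cusp forms of parallel weight
$\kappa=\frac m2+1$, see \eqref{lift}. The lifts of genus $0$ are the constants.

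\begin{theoB}
Let $V$ be an anisotropic realization with $d_+\ge1$, and let $Y$ be $S$ or any component of $S$.

{\rm(i)} The assignment $z(T,\ph)\mapsto[Z(T,\ph)]|_Y$ defines an injective ring homomorphism
$$\cR^\bullet\longrightarrow H^{2d_+\bullet}(Y)$$
which carries $\deg$ to $\deg_Y$. In particular, $\SC^\bullet(V)^\natural=\SC^\bullet(V)$.

{\rm(ii)} For $2r\le m$, let $P^r\subset\cR^r$ be the kernel of $c^{m-2r+1}$. It is spanned by the classes of the lifts of
cusp forms of genus $r$, and
$$\cR^n=\bigoplus_{r\le\min(n,m-n)}c^{n-r}P^r .$$
The map $c^{m-2n}:\cR^n\to\cR^{m-n}$ is bijective for $2n\le m$, and
$(-1)^{rd_+}\deg(p\,\bar p\,c^{m-2r})>0$ for $0\ne p\in P^r$.
\end{theoB}

\begin{cor}\label{cor}
Let $(V,Y)$ and $(V',Y')$ be two pairs as in Theorem B. Then
$$\sum_i a_i[Z_V(T_i,\ph_i)]=0\ \text{ in }H^\bullet(Y)\iff\sum_i a_i[Z_{V'}(T_i,\ph_i)]=0\ \text{ in }H^\bullet(Y').$$
The special cycles twisted by characters of the component group, as in \cite[Remark 1.2]{K20}, span a ring isomorphic to
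$H^0(S)\otimes\cR^\bullet$, and this ring is also the same for $V$ and $V'$.
\end{cor}

When $d_+$ is even and $2n\le m$, it follows from \cite[Lemma 4.7(i)]{K20} that these cohomological relations are exactly the linear
identities among the representation numbers of the totally definite realization.

On a non-compact variety the top cohomology vanishes, so Theorem B(i) cannot hold as it stands. Let $\cH^n(V)$ be the space
of differential forms spanned by the $\Omega^{n-r}\wedge\Theta$, where $0\le r\le n$ and $\Theta$ is the lift of a cusp form of genus $r$.

\begin{theoC}
Let $V$ be an isotropic realization, so that $d_+=d\ge2$, and let $w\in\{1,2\}$ be its Witt index. Let $Y$ be $S$ or any component.

{\rm(i)} The forms in $\cH^n(V)$ are harmonic and square integrable, so that $\cH^n(V)$ is a subspace of the intersection
cohomology of the Baily--Borel compactification, in the limit over $K$. There is a unique $\zz(T,\ph)\in\cH^n(V)$ such that
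\begin{equation}\label{period}
\int_{S_K}\zz(T,\ph)\wedge\eta=\int_{Z(T,\ph)}\eta\qquad\text{for all }\eta\in\cH^{m-n}(V).
\end{equation}
Both integrals converge absolutely, and the de Rham class of $\zz(T,\ph)$ is $[Z(T,\ph)]$.

{\rm(ii)} The assignment $z(T,\ph)\mapsto\zz(T,\ph)$ defines an isomorphism $\zz:\cR^n\to\cH^n(V)$, and restriction to $Y$ is injective
on $\cH^n(V)$. If $z_i\in\cR^{n_i}$ and $n_1+\dots+n_k=m$, then
$$\deg_Y\big(\zz(z_1)\wedge\dots\wedge\zz(z_k)\big)=\deg(z_1\cdots z_k).$$

{\rm(iii)} The assignment $z(T,\ph)\mapsto[Z(T,\ph)]|_Y$ defines a ring homomorphism $\cR^\bullet\to H^{2d\bullet}(Y)$. It is
injective on $\cR^n$ for $2n\le m+1-w$.
\end{theoC}

The cases $k=2,3$ of (ii) say that $\zz$ is an isometry, and a ring isomorphism when $\cH^\bullet(V)$ is given the product defined by
its triple integrals. We do not determine the kernel in (iii) for $m+1-w<2n<2m$, we do not prove \eqref{period} for arbitrary square
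integrable harmonic forms $\eta$, and we make no claim about Chow groups.

{\bf Example.} Take $F=\Q(\mu_{19})^+$, $m=3$ and $d_+$ odd, as in \cite[\S1.2]{K20}. There are $255$ anisotropic spaces, with varieties of
dimensions $3$, $9$, $15$ and $21$. The special cycles satisfy the same cohomological relations on every component of each of them. The one remaining space
has $d_+=9$ and gives a non-compact variety of dimension $27$. By Theorem C(iii), its special cycles of codimension $9$ satisfy in $H^{18}$ exactly
the relations that the Humbert surfaces satisfy in $H^2$ of the compact threefolds.

\subsection{Outline of contents}
Section~\ref{sec2} contains the Siegel--Weil formula. In Section~\ref{sec3} we show that lifts of cusp forms are primitive, and we express
each special cycle class through such lifts in a way that does not depend on the realization. Theorems B and C are deduced in
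Section~\ref{sec4}.

\section{The Siegel--Weil formula on a connected component}\label{sec2}

In this section $V$ is any realization and $1\le n\le m$.

\subsection{Theta forms}\label{sec2.1}
Let $\ph_\infty$ be the product of the Kudla--Millson forms $\ph^{(n)}_\s\in S(V_\s^n)\otimes A^{n,n}(D_\s)$, $\s\in\Sigma_+$, and of the
Gaussians $\ph^+_\s$ at the other real places. For $\tau\in\HH_n^d$ with imaginary part $v$, the theta form is given on $D\times\{g\}$ by
$$\theta(\tau,\ph)=\sum_{x\in V^n}\ph(g^{-1}x)\,e(\tr Q(x)\re\tau)\,\ph_\infty(xv^{1/2}).$$
Here $e(t)=e^{2\pi it}$, and traces include a sum over the real places. This is a closed form on $S_K$, of type $(n,n)$ in each factor $D_\s$.
We recall its properties from \cite{KM86,KM90} and \cite[\S5.3]{K19}. First,
\begin{equation}\label{mult}
\theta(\diag(\tau_1,\tau_2),\ph_1\otimes\ph_2)=\theta(\tau_1,\ph_1)\wedge\theta(\tau_2,\ph_2),\qquad
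\overline{\theta(\tau,\ph)}=\theta(-\bar\tau,\bar\ph).
\end{equation}
Next, let $\cG_n$ be the group of pairs consisting of an element of $\Sp_n(F)$ and a holomorphic square root of its automorphy factor of parallel weight one.
It acts on functions on $\HH_n^d$ in weight $\kappa$, and
\begin{equation}\label{transf}
\theta(\cdot,\ph)|\gamma=\theta(\cdot,\ph^\gamma),\qquad\gamma\in\cG_n .
\end{equation}
The action $\ph\mapsto\ph^\gamma$ comes from the finite part of the Weil representation $\omega$, so it \emph{depends only on $\VV$}. Each $\ph$ is fixed
by an arithmetic subgroup. Finally,
\begin{equation}\label{KM}
[\theta(\tau,\ph)]=\sum_{T\ge0}[Z(T,\ph)]\,e(\tr T\tau)\qquad\text{in }H^{2nd_+}(S_K).
\end{equation}
Compactness is assumed in \cite{K19}, but it plays no role in \eqref{KM}. Indeed, up to the factor $\ph(g^{-1}x)e(\tr Q(x)\tau)$, the term of index $x$ is the pullback of a
Mathai--Quillen Thom form by the section defined by $xv^{1/2}$, see \cite{Garcia,Bran}. The transgression formula, whose sum over $x$ converges locally uniformly, shows that the class of the
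coefficient of $e(\tr T\tau)$ is independent of $v$. For $v=t\cdot1_n$ and $t\to\infty$, this coefficient tends to the current \eqref{defZ}.
Note that \eqref{prod} follows from \eqref{mult} and \eqref{KM}.

We also need the Fock model at a place $\s\in\Sigma_+$. Fix a base point of $D_\s$ and an orthogonal basis $b_1,\dots,b_{m+2}$ of $V_\s$ with $(b_k,b_k)=\pm1$,
whose last two vectors span the base point. Let $x_{kj}$ be the coordinates on $V_\s^n$. For a polynomial $P$ in an $m\times n$ matrix $y=(y_{\alpha j})$, put
$$\langle P\rangle=P\Big(x_{\alpha j}-\frac1{2\pi}\frac{\partial}{\partial x_{\alpha j}}\Big)\exp\Big(-\pi\sum_{k,j}x_{kj}^2\Big)\in S(V_\s^n).$$
Write $\mathfrak{sp}_n(\C)=\mathfrak k+\mathfrak p^++\mathfrak p^-$, where $\mathfrak p^-$ annihilates holomorphic forms. The following facts are from \cite[\S\S5--8]{KM90}.
\begin{itemize}
\item[(F1)] There is a unitary basis $\xi_1,\dots,\xi_m$ of the $(1,0)$-forms at the base point such that $\ph_\s^{(n)}$ is there a constant multiple of
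$$\langle\zeta_1\wedge\zeta_1'\wedge\dots\wedge\zeta_n\wedge\zeta_n'\rangle,\qquad
\zeta_j=\sum_\alpha y_{\alpha j}\xi_\alpha,\quad\zeta_j'=\sum_\alpha y_{\alpha j}\bar\xi_\alpha .$$
\item[(F2)] There are $R_{ij}\in\mathfrak p^+$ with $\omega(R_{ij})\langle P\rangle=\langle({}^tyy)_{ij}P\rangle$ for all $P$.
\item[(F3)] For $R\in\mathfrak p^-$ there is an $\SO(V_\s)^0$-invariant Schwartz form $\psi_R$ with $\omega(R)\ph_\s^{(n)}=d\psi_R$.
\end{itemize}
As in \cite{K20}, define $\breve\ph_\s\in S(V_\s^n)$ by $\ph_\s^{(n)}\wedge\Omega_\s^{m-n}=\breve\ph_\s\,\Omega_\s^m$ at the base point.
By (F1) and the Cauchy--Binet formula,
\begin{equation}\label{det}
\breve\ph_\s=\text{const}\cdot\langle\det({}^tyy)\rangle .
\end{equation}
In particular, $\breve\ph_\s$ is invariant under $\mathrm O(m)\times\mathrm O(2)$. For $\phi\in S(V(\A)^n)$ and $g\in G(\A)$, put
$$\vartheta(\tau,g;\phi)=\sum_{x\in V^n}e(\tr Q(x)\re\tau)\,\phi(g^{-1}xv^{1/2}).$$
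The ratio of $\theta(\tau,\ph)\wedge\Omega^{m-n}$ to $\Omega^m$, pulled back to $G(\A)$, is $\vartheta(\tau,g;\breve\ph_\infty\otimes\ph)$, where
$\breve\ph_\infty$ is the product of the $\breve\ph_\s$ and the Gaussians.

\subsection{Convergence}
Weil's criterion \cite{Weil} for the integrability of $\vartheta$ fails for isotropic $V$ when $n>m-w$. For our Schwartz function, however, the divergent terms
vanish. Cancellation of this kind appears over $\Q$ in \cite{Funke,Du}, and in the study of boundary values in \cite{FM}.

\begin{lem}\label{vanish}
If $L\subset V_\s$ is totally isotropic of dimension $k>m-n$, then
$$\int_{L^n}\breve\ph_\s(x+l)\,dl=0\qquad\text{for all }x\in(L^\perp)^n.$$
\end{lem}
\begin{proof}
By invariance under $\mathrm O(m)\times\mathrm O(2)$, we may assume that $L$ is spanned by the vectors $b_\alpha+b_{m+\alpha}$, $1\le\alpha\le k$. Then
$(L^\perp)^n$ is defined by $x_{\alpha j}=x_{m+\alpha,j}$ for $\alpha\le k$, and we integrate over these common values. If $P$ is a monomial, $\langle P\rangle$ is a
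product of Hermite functions $h_a$. Its integral has a factor $\int_\R h_a(s)h_0(s)\,ds$ for each $\alpha\le k$ and each $j$, where $a$ is the exponent of $y_{\alpha j}$ in $P$.
So the integral vanishes if $P$ involves one of the first $k$ rows of $y$. Every monomial of $\det({}^tyy)$ does, because fewer than $n$ rows remain.
\end{proof}

\begin{lem}\label{conv}
Let $V$ be isotropic, and let $\phi\in S(V(\A)^n)$ be a product of local functions, one of which is $\breve\ph_\s$. Then
$|\vartheta(\tau,g;\phi)|\le C(\tau)M(g)$, where $M$ is integrable on $\SO(V)(F)\back\SO(V)(\A)$ and $C(\tau)$ is polynomially bounded in $\tau$ and $v^{-1}$.
\end{lem}
\begin{proof}
Write $V=L\oplus V_0\oplus L^*$, with $V_0$ anisotropic and $L$, $L^*$ totally isotropic, with dual bases $e_i$, $e_i^*$. Suppose first that $w=2$.
For $t_1,t_2>0$, let $a(t)$ multiply $e_i$ by $t_i$ and $e_i^*$ by $t_i^{-1}$ at every real place. A point of a Siegel set has the form $g=a(t)k$, with $k$ in a fixed compact set and with $t_1/t_2$ and $t_2$ bounded below.
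In the variable $t$, Haar measure on the Siegel set is dominated by
\begin{equation}\label{haar}
t_1^{-dm}\,t_2^{-d(m-2)}\,d^\times t_1\,d^\times t_2 .
\end{equation}
(If $V_0=0$, a Siegel set is covered by two such regions, exchanged by $e_2\leftrightarrow e_2^*$.)

Put $\phi'(x)=e(\tr Q(x)\re\tau)\,\phi(k^{-1}xv^{1/2})$. Its finite part ranges over a finite set, and its Schwartz seminorms are polynomially bounded in $\tau$ and $v^{-1}$,
uniformly in $k$. Its component at $\s$ still satisfies the conclusion of Lemma~\ref{vanish}, because $Q(x+l)=Q(x)$ there. Poisson summation along $L^n$ gives
$$\vartheta(\tau,g;\phi)=(t_1t_2)^{dn}\sum_{x_0\in V_0^n}\ \sum_{\mu_1,\mu_2\in F^{2n}}\widehat{\phi'}(x_0,t_1\mu_1,t_2\mu_2).$$
Here $\widehat{\phi'}$ is the partial Fourier transform, and $\mu_i$ consists of the $e_i^*$-coordinates and the variables dual to the $e_i$-coordinates.

The terms with $\mu_1\ne0$ contribute $O(t_1^{-A})$ for every $A$. The terms with $\mu_1=0$ and $\mu_2\ne0$ contribute $O(t_1^{dn}t_2^{-A})$, which is integrable for
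\eqref{haar} if $n<m$. If $n=m$, they vanish by Lemma~\ref{vanish} for the line spanned by $e_1$. The terms with $\mu_1=\mu_2=0$ contribute $O((t_1t_2)^{dn})$, which is integrable if
$n\le m-2$. If $n\ge m-1$, they vanish by Lemma~\ref{vanish} for $L$.

If $w=1$, the measure is $t_1^{-dm}d^\times t_1$. The terms with $\mu_1\ne0$ decrease rapidly. The others contribute $O(t_1^{dn})$, and they vanish if $n=m$.
\end{proof}

\subsection{The degree formula}
The next lemma belongs to the classical theory of singular modular forms \cite{Res}. We include a proof in the form that we need.

\begin{lem}\label{sing}
Let $f$ be a holomorphic Hilbert--Siegel modular form of genus $n\le m$ and weight $\kappa$. If the Fourier coefficients of $f|\gamma$ vanish at all nonsingular $T$, for every
$\gamma\in\cG_n$, then $f=0$.
\end{lem}
\begin{proof}
Let $\Delta=\det\big(\frac{1+\delta_{ij}}2\,\partial/\partial\tau_{\s,ij}\big)$ for one place $\s$. Then $\Delta(f|\gamma)=0$ for all $\gamma\in\cG_n$, hence by density for all $\gamma$ in the
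real metaplectic group. The holomorphic functions with this property form a closed invariant space. If this space is nonzero, it contains a function that does not vanish at $i1_n$.
Averaging against a character over the rotations of the bounded model about this point, we find that it contains $\prod_{\s'}\det(\tau_{\s'}+i)^{-\kappa}$. But by Cayley's identity,
$$\Delta\det(\tau_\s+i)^{-\kappa}=(-1)^n\prod_{j=0}^{n-1}\Big(\kappa-\frac j2\Big)\cdot\det(\tau_\s+i)^{-\kappa-1}\ne0.\qedhere$$
\end{proof}

Let $E(\tau,\ph)$ be the value at $s=\kappa-\frac{n+1}2$ of the Siegel Eisenstein series of weight $\kappa$ attached to $\ph\in S(\VV^n)$, as in \cite[\S2.3]{K20} but
without the sign $(-1)^{md_+}$. It depends only on $\VV$ and $\ph$.

\begin{theoA}
For every realization $V$, for $Y=S$ or any component of $S$, and for $1\le n\le m$,
$$\deg_Y\big(\theta(\tau,\ph)\wedge\Omega^{m-n}\big)=E(\tau,\ph).$$
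The integral converges absolutely and is holomorphic in $\tau$.
\end{theoA}

For anisotropic $V$ and $Y=S$ this is the Siegel--Weil formula, in the form given in \cite[Proposition 2.2 and \S4.4]{K20}. We reduce to that case by comparing nonsingular Fourier coefficients, a strategy
taken from Kudla and Rallis \cite{KR}.

\begin{proof}
Call the left side $I_{V,Y}(\tau,\ph)$. It converges by Lemma~\ref{conv}, and it transforms as in \eqref{transf}.

\emph{Step 1: holomorphy.} For anisotropic $V$ this follows from \eqref{KM}. Otherwise $d_+=d\ge2$. Fix a place $\s$, an element $R\in\mathfrak p^-$ at $\s$, and a second real place $\s'$.
By (F3), applying $R$ to the integrand gives $d\beta$, where $\beta$ is the product of $\Omega^{m-n}$ with the theta form in which $\psi_R$ replaces $\ph_\s^{(n)}$.
In an invariant frame, the coefficients of $\beta$ and $d\beta$ are sums of functions $\vartheta(\tau,g;\phi)$ with $\phi_{\s'}=\breve\ph_{\s'}$. By Lemma~\ref{conv}, both forms are integrable,
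and we may differentiate under the integral sign. On a complete oriented Riemannian manifold, $\int d\beta=0$ whenever $\beta$ and $d\beta$ are integrable \cite{Gaffney}.
So $I_{V,Y}$ is holomorphic, and it is a modular form by Koecher's principle.

By Lemma~\ref{sing}, it now suffices to show that, for all $\ph$ and all totally positive definite $T$, the $T$-th coefficient $a_{V,Y}(T)$ of $I_{V,Y}(\cdot,\ph)$ is independent of $V$ and $Y$.
Since $n\le m$, such a $T$ is represented at every real place. By the Hasse--Minkowski theorem it is represented by all realizations or by none. In the latter case all the coefficients vanish. So let $x\in V^n$ satisfy
$Q(x)=T$, and put $V_1=U(x)^\perp$.

\emph{Step 2: independence of $V$, for $Y=S$.} Either $\dim V_1\ge3$, or $V_1$ is a plane that is definite at each real place. Hence $\SO(V_1)$ has automorphic quotient of finite volume and Tamagawa number $2$, as does $\SO(V)$.
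Put $\phi=\breve\ph_\infty\otimes\ph$. Unfolding by Witt's theorem, with Tamagawa measures as in \cite{Weil}, gives
$$a_{V,S}(T)\,e^{-2\pi\tr T}=\int_{\SO(V_1)(\A)\back\SO(V)(\A)}\phi(g^{-1}x)\,dg=C\prod_{\mathfrak q}\lambda_{\mathfrak q}\,O_{\mathfrak q}(T,\phi_{\mathfrak q})$$
for factorizable $\ph$. The same computation with $|\phi|$ justifies the unfolding. Here $\mathfrak q$ runs over all places, and $O_{\mathfrak q}(\cdot,\phi_{\mathfrak q})$ is the density of the image under $Q$ of the measure
$\phi_{\mathfrak q}\,dx$, with $dx$ self-dual. This density is continuous on nonsingular matrices. The constant $C$ and the convergence factors $\lambda_{\mathfrak q}$ depend only on $F$, $m$, $n$ and the discriminant of $V_1$.
They are the same for all realizations, and so are the factors at the finite places.

At a real place, the functions $g'\mapsto\omega(g')\breve\ph_\s(0)$ and $g'\mapsto\omega(g')\ph_\s^+(0)$ on the metaplectic group coincide \cite[Lemma 3.2]{K20}. Evaluate them at
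$g'=\left(\begin{smallmatrix}0&-1\\1&b\end{smallmatrix}\right)$. As functions of $b$, they become the Fourier transforms of the two densities, multiplied by the $n$-th powers of the Weil indices of the signatures $(m,2)$ and $(m+2,0)$.
These indices differ by a sign, so
$$O_\s(T,\breve\ph_\s)=(-1)^nO_\s(T,\ph^+_\s).$$
Since the parity of $d_+$ is fixed, $a_{V,S}(T)$ is independent of $V$.

\emph{Step 3: independence of $Y$.} Let $d_+\ge1$. The spinor norm identifies $\pi_0(S_K)$ with a finite quotient of the id\`ele class group of $F$ \cite[\S1.1]{K20}. So for a component $X$, the difference $I_{V,X}-I_{V,S}$ is a
linear combination of the integrals
$$\int_{G(\Q)Z(\R)\back G(\A)}\vartheta(\tau,g;\phi)\,\chi(\nu(g))\,dg,$$
where $Z=R_{F/\Q}\mathbb G_m$ and $\chi\neq1$ is an id\`ele class character of finite order. By unfolding, the $T$-th coefficient of this integral vanishes unless $\chi\circ\nu$ is trivial on $\GSpin(V_1)(\A)$.
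If $n<m$, the spinor norms of this group include all finite id\`eles, which would force $\chi=1$. If $n=m$, they are the norms from a CM extension of $F$. Then $\chi$ must be the quadratic character of that extension, and $\chi_\s(-1)=-1$ at every real place.
But for $\s\in\Sigma_+$, the product of the reflections in $b_1$ and $b_{m+1}$ fixes $\breve\ph_\s$ and has negative spinor norm. Translating $g$ by it shows that the integral is zero.
\end{proof}

\begin{rem}
The second real place in Step 1 is essential. For an isotropic ternary space over $\Q$, the integral is Zagier's non-holomorphic Eisenstein series of weight $3/2$, for a suitable $\ph$ \cite{Funke}.
\end{rem}

\section{Lifts of cusp forms}\label{sec3}

Let $1\le r\le m$, let $f$ be a cusp form of genus $r$ and weight $\kappa$, and let $\ph\in S(\VV^r)$. The Kudla--Millson lift is the Petersson product
\begin{equation}\label{lift}
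\Theta_V(\bar f\otimes\ph)=(\theta(\cdot,\ph),f)=\frac1{\mathrm{vol}(\Gamma'\back\HH_r^d)}\int_{\Gamma'\back\HH_r^d}\theta(\tau,\ph)\,\overline{f(\tau)}\,N(\det v)^\kappa\,d\mu(\tau),
\end{equation}
where $\Gamma'\subset\cG_r$ is any arithmetic subgroup fixing $f$ and $\ph$. It is a closed form of type $(r,r)$ in each factor. Let $\cC^r$ be the tensor product of the space of all such $\bar f$ with $S(\VV^r)$, and extend $\Theta_V$
linearly to $\cC^r$. Put $\cC^0=\C$ and $\Theta_V(1)=1$. The spaces $\cC^r$ do not depend on the realization.

Replacing $f(\tau)$ by $\overline{f(-\bar\tau)}$ and $\ph$ by $\bar\ph$ defines an antilinear involution $u\mapsto u^*$ of $\cC^r$. By \eqref{mult}, we have $\overline{\Theta_V(u)}=\Theta_V(u^*)$.

\subsection{Primitivity}
Let $\Lambda_\s$ denote contraction with the K\"ahler form $-\Omega_\s$.

\begin{prop}\label{prim}
Let $d_+\ge1$, $u\in\cC^r$ and $\Theta=\Theta_V(u)$. Then $\Lambda_\s\Theta=0$ for all $\s\in\Sigma_+$. Consequently $\Theta$ is harmonic, and
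\begin{align}
\Omega^k\wedge\Theta&=0&&\text{if $k\ge0$ and $k>m-2r$,}\label{lef}\\
\Theta\wedge\bar\Theta\wedge\Omega^{m-2r}&=(-1)^{rd_+}C\,|\Theta|^2\,\Omega^m&&\text{if $2r\le m$,}\label{HR}
\end{align}
with a constant $C>0$. In particular, $\Theta=0$ if $2r>m$.
\end{prop}
\begin{proof}
We may assume that $r\ge1$ and $u=\bar f\otimes\ph$, and we work at one point of $D$, taken as base point. The contraction of $\zeta_i\wedge\zeta_j'$ is a constant multiple of $({}^tyy)_{ij}$. So by (F1) and (F2),
$$\Lambda_\s\ph_\s^{(r)}=\sum_{i,j}\langle({}^tyy)_{ij}P_{ij}\rangle=\sum_{i,j}\omega(R_{ij})\langle P_{ij}\rangle$$
for certain polynomials $P_{ij}$ with values in the exterior algebra. Write \eqref{lift} as an integral over the quotient of the real metaplectic group by $\Gamma'$, and let $\tilde f$ be the function on this group attached to $f$.
Then $\Lambda_\s\Theta$ is a sum of integrals
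$$\int(R_{ij}\theta_{ij})\,\overline{\tilde f}=-\int\theta_{ij}\,\overline{\bar R_{ij}\tilde f},$$
where the $\theta_{ij}$ are theta series. The integration by parts is allowed because theta series and their derivatives have moderate growth and $\tilde f$ is cuspidal. Since $\bar R_{ij}\in\mathfrak p^-$ annihilates $\tilde f$, we get $\Lambda_\s\Theta=0$.

A closed primitive form of pure type is harmonic, by the K\"ahler identities. At each point, $\Theta$ lies in the tensor product over $\Sigma_+$ of the spaces of primitive $(r,r)$-forms on $\C^m$.
Formulas \eqref{lef} and \eqref{HR} are the Lefschetz and Hodge--Riemann relations of linear algebra, applied in each factor.
\end{proof}

\subsection{A decomposition common to all realizations}
Put $\cC_n=\bigoplus_{r=0}^n\cC^r$. For $u=(u_r)\in\cC_n$, put
$$h_V(u)=\sum_{r=0}^n\Omega^{n-r}\wedge\Theta_V(u_r).$$
Thus $\cH^n(V)=h_V(\cC_n)$.

\begin{prop}\label{decomp}
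Let $0\le n\le m$. For $T\in\Sym_n(F)$ and $\ph\in S(\VV^n)$, there is an element $u(T,\ph)\in\cC_n$ such that
$$[Z_V(T,\ph)]=[h_V(u(T,\ph))]\qquad\text{for every realization }V.$$
Conversely, $[h_V(u)]\in\SC^n(V)^\natural$ for all $u\in\cC_n$.
\end{prop}
\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. Let $\Gamma'$ fix $\ph$, and let $M$ be the finite-dimensional space of modular forms of genus $n$ and weight $\kappa$ for $\Gamma'$. Write $a_T$ for the $T$-th Fourier coefficient.
Consider the linear forms $\Phi\mapsto a_{T'}(\Phi|\gamma)$ on $M$, with $T'$ singular and $\gamma\in\cG_n$, and the forms $\Phi\mapsto(\Phi,f)$, with $f\in M$ cuspidal. An element of their common kernel is a cusp form orthogonal to itself, so
they span the dual of $M$. Hence
$$a_T(\Phi)=(\Phi,f)+\sum_i\lambda_i\,a_{T_i}(\Phi|\gamma_i)\qquad\text{for all }\Phi\in M,$$
with $f$ cuspidal and finitely many singular $T_i$. No realization enters these choices. Apply this identity to $[\theta(\tau,\ph)]\in M\otimes H^{2nd_+}(S_K)$. By \eqref{transf} and \eqref{KM},
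$$[Z_V(T,\ph)]=[\Theta_V(\bar f\otimes\ph)]+\sum_i\lambda_i\,[Z_V(T_i,\ph^{\gamma_i})].$$
For a singular $T'$, choose $a\in\GL_n(F)$ with ${}^taT'a=\diag(T'',0)$. If $Q(x)=T'$ and $U(x)$ is totally positive definite, the last component of $xa$ is zero. So \eqref{defZ} gives
\begin{equation}\label{singZ}
Z_V(T',\ph')=\Omega\wedge Z_V(T'',\ph''),\qquad\ph''(x'')=\ph'((x'',0)a^{-1}),
\end{equation}
for every realization, and the induction hypothesis applies.

For the converse, the $a_T$ also span the dual of $M$. So $[\Theta_V(\bar f\otimes\ph)]$ is a finite combination of special cycle classes, and such classes are preserved by multiplication by $c$.
\end{proof}

\section{Comparison results}\label{sec4}

\subsection{The kernel of the pairing}

\begin{lem}\label{indep}
Let $u_i\in\cC_{n_i}$, with $n_1+\dots+n_k=m$. Then
$$B(u_1,\dots,u_k)=\deg_Y\big(h_V(u_1)\wedge\dots\wedge h_V(u_k)\big)$$
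converges absolutely and is independent of $V$ and $Y$.
\end{lem}
\begin{proof}
By linearity, and after discarding the factors of genus $0$, the integrand is
$$\Theta_V(\bar f_1\otimes\ph_1)\wedge\dots\wedge\Theta_V(\bar f_l\otimes\ph_l)\wedge\Omega^{m-r},$$
where $r\le m$ is the sum of the genera. By \eqref{mult}, this is the iterated Petersson product of
$\theta(\diag(\tau_1,\dots,\tau_l),\otimes\ph_i)\wedge\Omega^{m-r}$ with $f_1,\dots,f_l$. Lemma~\ref{conv}, applied at each cusp by means of \eqref{transf}, and the rapid decrease of the $f_i$ allow us to use Fubini's theorem.
By Theorem A, the result is the iterated Petersson product of $E(\diag(\tau_1,\dots,\tau_l),\otimes\ph_i)$ with the $f_i$.
\end{proof}

Let $\cN_n=\{u\in\cC_n\mid B(u,\cC_{m-n})=0\}$. This space depends only on $\VV$.

\begin{prop}\label{key}
Let $d_+\ge1$. For $u=(u_r)\in\cC_n$ the following are equivalent:
\begin{itemize}
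\item[(a)] $u\in\cN_n$;
\item[(b)] $\Theta_V(u_r)=0$ on $S$ for all $r\le\min(n,m-n)$;
\item[(c)] the form $h_V(u)$ vanishes on $Y$.
\end{itemize}
If $V$ is anisotropic, they are also equivalent to
\begin{itemize}
\item[(d)] the class of $h_V(u)$ in $H^\bullet(Y)$ is zero.
\end{itemize}
\end{prop}
\begin{proof}
Let $r\le\min(n,m-n)$, and regard $u_r^*$ as an element of $\cC_{m-n}$. For $s\ne r$ we have $m-r-s>m-2\max(r,s)$. So
$\Theta_V(u_s)\wedge\Theta_V(u_r^*)\wedge\Omega^{m-r-s}=0$ by \eqref{lef}, and \eqref{HR} gives
\begin{equation}\label{norm}
B(u,u_r^*)=(-1)^{rd_+}C\deg_S\big(|\Theta_V(u_r)|^2\,\Omega^m\big).
\end{equation}
Thus (a) implies (b). The terms of $h_V(u)$ with $r>m-n$ vanish by \eqref{lef}, because $n-r>m-2r$. So (b) implies (c). Computing $B$ on $Y$, we see that (c) implies (a).
Clearly (c) implies (d), and if $Y_K$ is compact, then (d) implies (a) by Stokes' theorem.
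\end{proof}

Let $V$ be any anisotropic realization, possibly with $d_+=0$. By Proposition~\ref{decomp}, the map $u\mapsto[h_V(u)]$ sends $\cC_n$ onto $\SC^n(V)^\natural$, and it pulls the intersection pairing back to $B$. Hence
$\SC^n(V)=\cC_n/\cN_n$, with $z(T,\ph)$ the class of $u(T,\ph)$. Together with \eqref{prod}, this recovers Kudla's comparison, in the form
\begin{equation}\label{R}
\cR^n=\cC_n/\cN_n .
\end{equation}
If $u_i$ represents $z_i\in\cR^{n_i}$ and $\sum n_i=m$, then $\deg(z_1\cdots z_k)=B(u_1,\dots,u_k)$.

\subsection{The compact case}

\begin{proof}[Proof of Theorem B]
By \eqref{R} and the equivalence of (a) and (d), the map $u\mapsto[h_V(u)]|_Y$ induces an injection of $\cR^n$ into $H^{2nd_+}(Y)$. It sends $z(T,\ph)$ to $[Z(T,\ph)]|_Y$ by Proposition~\ref{decomp}.
It is multiplicative by \eqref{prod}, and it preserves degrees by Lemma~\ref{indep}. This proves (i).

For $2r\le m$, let $\tilde P^r$ be the image of $\cC^r$ in $\cR^r$. The equivalence of (a) and (b) says that
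$$\bigoplus_{r\le\min(n,m-n)}\tilde P^r\longrightarrow\cR^n,\qquad(p_r)\longmapsto\sum_rc^{n-r}p_r,$$
is bijective. The left side is unchanged when $n$ is replaced by $m-n$, so $c^{m-2n}$ is bijective for $2n\le m$. Comparing the decompositions of $\cR^r$ and $\cR^{m-r+1}$, we see that $\tilde P^r$ is the kernel $P^r$ of $c^{m-2r+1}$.
The positivity follows from \eqref{HR}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Each of the two relations is equivalent to $\sum a_iz(T_i,\ph_i)=0$. The twisted cycles span the image of $H^0(S)\otimes\cR^\bullet$ in $H^\bullet(S)$. Suppose that $\sum\epsilon_iz_i=0$ in $H^\bullet(S)$, with $\epsilon_i\in H^0(S)$ and
with linearly independent $z_i\in\cR^\bullet$. Restricting to each component shows that all the $\epsilon_i$ vanish. Finally, the spinor norm identifies $H^0(S)$ with the space of locally constant functions on $\A_{F,f}^\times/F_+^\times$, for every realization with $d_+\ge1$.
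\end{proof}

\begin{rem}
(i) Averaging over $K$ shows that the special cycles with $K$-invariant weights span the ring $(\cR^\bullet)^K$ in $H^\bullet(S_K)$. This is a finite-dimensional algebra with Poincar\'e duality, and it satisfies the hard Lefschetz theorem and the Hodge--Riemann relations.

(ii) The image of $\cR^\bullet$ in $H^\bullet(X)$ contains the class of each individual connected cycle $\Gamma_x\back D_x^+$, with $T=Q(x)$ totally positive definite. For $n=m$ this is clear, since the top cohomology is spanned by $c^m$. For $n<m$, write $\Gamma=G(\Q)_+\cap K_0$, and let $\Gamma^1$ and $K^1$ be the
intersections of $\Gamma$ and $K_0$ with $\Spin(V)$. The orbit $\Gamma x$ is a finite union of $\Gamma^1$-orbits, and $K^1x$ is compact and open in $Q^{-1}(T)\subset\VV^n$. So it suffices to check that $V^n\cap K^1x=\Gamma^1x$.
The spaces $V$ and $U(x)^\perp$ have the same group of rational spinor norms \cite[101:8]{OM}, so a rational point $kx$ equals $\gamma x$ for some $\gamma\in\Spin(V)(F)$. Strong approximation for $\Spin(U(x)^\perp)$, applied to $\gamma^{-1}k$, lets us take $\gamma\in\Gamma^1$.
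\end{rem}

\subsection{The non-compact case}
For any realization, put $\zz(T,\ph)=h_V(u(T,\ph))$. We first check that this form computes periods.

\begin{lem}\label{per}
For every realization and every $\eta\in\cH^{m-n}(V)$, the integral of $\eta$ over $Z(T,\ph)$ converges absolutely, and \eqref{period} holds.
\end{lem}
\begin{proof}
For anisotropic $V$ this is Poincar\'e duality, since $\zz(T,\ph)$ represents $[Z(T,\ph)]$. Let $\eta=h_V(u')$, and divide both sides of \eqref{period} by $\int_{S_K}\Omega^m$. The left side becomes $B(u(T,\ph),u')$. So it suffices to show that the right side converges and becomes
independent of $V$.

By \eqref{singZ} we may assume that $T$ is totally positive definite, the case $n=0$ being covered by Lemma~\ref{indep}. As in the proof of Theorem A, we may assume that $T=Q(x)$ with $x\in V^n$. By linearity, we may assume that the restriction of $\ph$ to $Q^{-1}(T)\subset\VV^n$ is the characteristic function of
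one orbit $K\mathbf x$. By Witt's theorem, $\mathbf x=g^{-1}x$ with $g\in G(\A_f)$, and $Z(T,\ph)$ is the push-forward of the Shimura variety $S_1$ of $V_1=U(x)^\perp$, of level $\GSpin(V_1)(\A_f)\cap gKg^{-1}$, under translation by $g$.
Note that $V_1$ is a realization of $\mathbf x^\perp\subset\VV$. The normalized right side of \eqref{period} is
$$\frac{\int_{S_1}\Omega^{m-n}}{\int_{S_K}\Omega^m}\cdot\deg_{S_1}(\eta|_{S_1}).$$
The first factor is the $T$-th coefficient of $E(\tau,\ph)$. To see this, unfold that coefficient in Theorem A and apply the Thom lemma of Kudla and Millson \cite{KM88,KM90},
$$\int_{\Gamma_x\back D^+}\ph_\infty(x)\wedge\beta=e^{-2\pi\tr T}\int_{\Gamma_x\back D_x^+}\beta,$$
with $\beta=\Omega^{m-n}$. The lemma holds for bounded closed forms $\beta$ and cycles of finite volume.

The second factor is $1$ for $\eta=\Omega^{m-n}$. Now let $\eta=\Theta_V(\bar f\otimes\ph')\wedge\Omega^{m-n-r}$, with $f$ of genus $r$ and $1\le r\le m-n$. The restriction of the Kudla--Millson form to $D_x$ is the product of the Gaussian of $U(x)$ and the
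Kudla--Millson form of $V_1$ \cite{KM86}. Hence
$$\theta(\tau,\ph')|_{S_1}=\sum_{a\in M_{n,r}(F)}e(\tr({}^taTa\,\tau))\ \theta_{V_1}(\tau,\ph'_a),\qquad\ph_a'(x_1)=\ph'(\mathbf xa+x_1),$$
where $x_1\in(\mathbf x^\perp)^r$, and only finitely many different functions $\ph'_a$ occur. By Lemma~\ref{conv} and Theorem A for $V_1$, the second factor converges absolutely and equals the Petersson product of
$\sum_ae(\tr({}^taTa\,\tau))E(\tau,\ph'_a)$ with $f$. This does not depend on $V$.
\end{proof}

\begin{proof}[Proof of Theorem C]
The lifts are harmonic by Proposition~\ref{prim}. They vanish if $2r>m$, and otherwise they are square integrable by \eqref{HR} and Lemma~\ref{indep}. Since $\Omega$ is parallel, all forms in $\cH^n(V)$ are harmonic and square integrable.
By Zucker's conjecture, proved in \cite{Loo,SS}, the square integrable harmonic $k$-forms on $S_K$ are identified with $IH^k(S_K^*)$, where $S_K^*$ is the Baily--Borel compactification. This identification is compatible with the maps to $H^k(S_K)$.

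By \eqref{R} and the equivalence of (a) and (c) in Proposition~\ref{key}, the map $h_V$ induces an isomorphism $\zz:\cR^n\to\cH^n(V)$, and restriction to $Y$ is injective on $\cH^n(V)$. The formula for degrees in (ii) is Lemma~\ref{indep}.
In particular, the pairing between $\cH^n(V)$ and $\cH^{m-n}(V)$ is nondegenerate, so \eqref{period} has at most one solution. The image $\zz(T,\ph)$ of $z(T,\ph)$ is a solution by Lemma~\ref{per}, and its class is $[Z(T,\ph)]$ by Proposition~\ref{decomp}.
This proves (i) and (ii).

The map in (iii) is $z\mapsto[\zz(z)]|_Y$, and it is multiplicative by \eqref{prod}. The boundary of $S_K^*$ has dimension $(w-1)d$, hence codimension $(m+1-w)d$. By the cosupport condition for the intersection complex \cite{GM}, the map
$IH^k(Y_K^*)\to H^k(Y_K)$ is injective for $k\le(m+1-w)d$. Taking $k=2nd$ completes the proof.
\end{proof}

\end{document}
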